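\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\lev}{\operatorname{lev}}
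\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[$p$-Rationality in arbitrary degree]
{On the $p$-rationality of irreducible characters of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, $P$ a Sylow $p$-subgroup of a finite group $G$, and
$\chi$ an irreducible character of $G$ whose conductor has $p$-part $p^a>1$.
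We prove that the degree of $\QQ(e^{2\pi i/p^a})$ over the field generated by
$e^{2\pi i/p}$ and the values of $\chi$ on $P$ divides $\chi(1)$. For odd
primes, this answers a question of Isaacs and Navarro and proves a conjecture
of Hung, Navarro and Tiep. It also determines the fields of values of those
irreducible characters of finite groups whose degree has a prescribed $p$-part.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. The \emph{conductor} $c(\chi)$ of a character $\chi$ of a
finite group $G$ is the least $n$ such that the field of values $\QQ(\chi)$
lies in $\QQ_n:=\QQ(e^{2\pi i/n})$. The exponent of $p$ in $c(\chi)$ is the
\emph{$p$-rationality level} $\lev(\chi)$. The characters of level at most $1$
are the \emph{almost $p$-rational} characters of Hung, Malle and Mar\'oti
\cite{HMM}.

The results of \cite{HMM} are guided by the McKay--Navarro conjecture, which
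counts the irreducible characters of $p'$-degree and given level inside a Sylow
normalizer. That conjecture does not tell us how to read the level of a single
character from a Sylow subgroup, and it is silent about degrees divisible by
$p$. For such degrees, restriction to a Sylow subgroup can lower the level. For
instance, let $p$ be odd, $a>b$, and $r\equiv1\pmod{p^b}$ a prime, and let
$C_{p^b}$ act faithfully on both factors of $C_{p^a}\times C_r$. A faithful
irreducible character of the semidirect product has degree $p^b$ and level $a$,
while its values on $p$-elements lie in $\QQ_{p^{a-b}}$.

Our main result says that, for odd $p$, no greater loss can occur.

\begin{theorem}\label{thm:A}
Let $p$ be an odd prime, $G$ a finite group and $P\in\Syl_p(G)$. Let
$\chi\in\Irr(G)$ have level $a\ge1$. Then
\[
[\QQ_{p^a}:\QQ_p(\chi_P)]\quad\text{divides}\quad\chi(1).
\]
\end{theorem}

When $p\nmid\chi(1)$, this is the statement conjectured by Navarro and Tiep
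\cite[Conjecture~C]{NT21}. Isaacs and Navarro proved that statement for
$p$-solvable groups, and asked in their Question~D whether the inequality
$[\QQ_{p^a}:\QQ_p(\chi_P)]\le\chi(1)_p$ holds in arbitrary degree; see the
accounts in \cite[\S1]{HNT} and \cite[\S1]{ZL}. Zhou and Liu \cite{ZL} recently
answered this for $p$-solvable groups. Cases of the Navarro--Tiep conjecture
for other groups are treated in \cite{HSF,Hung}. Theorem~\ref{thm:A} answers
Question~D for all finite groups and all odd primes.

Question~D led Hung, Navarro and Tiep to conjecture that
$[\QQ_{p^a}(\chi):\QQ_p(\chi)]$ always divides $\chi(1)$
\cite[Conjecture~B]{HNT}. They verified this for $p$-solvable groups,
alternating groups, and several families of linear and unitary groups. They
also constructed characters with every field that their conjecture allows. For
odd $p$ the conjecture follows from Theorem~\ref{thm:A}, which completes the
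following classification. We write $v$ for the $p$-adic valuation.

\begin{theorem}\label{thm:B}
Let $p$ be an odd prime, $b\ge0$ an integer, and $\FF$ an abelian number field
whose conductor has $p$-part $p^a$. The following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\FF=\QQ(\chi)$ for some irreducible character $\chi$ of a finite group
with $\chi(1)_p=p^b$;
\item $v([\FF\QQ_{p^a}:\FF])\le b$.
\end{enumerate}
\end{theorem}

Both theorems come from a congruence. For a $p$-group $P$, let $\mho_j(P)$ be
the subgroup generated by the $p^j$-th powers.

\begin{theorem}\label{thm:C}
Let $p$ be an odd prime, $G$ a finite group, $P\in\Syl_p(G)$, and
$\chi\in\Irr(G)$ with $\chi(1)_p=p^b$. If $b<\ell<\lev(\chi)$, then the
multiplicity of the trivial character in the restriction of $\chi$ to
$\mho_\ell(P)$ is divisible by $p^{b+1}$.
\end{theorem}

The same multiplicity is used by Zhou and Liu \cite[\S3]{ZL}, who build on an
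invariant of Isaacs and Navarro. Their proof rests on the factorization of
primitive characters of $p$-solvable groups into $p$-special and $p'$-special
parts. We replace it by three ingredients. The first is a stronger system of
congruences that survives induction and multiplication by almost $p$-rational
characters of any degree. The second is that Lusztig induction, suitably
extended to automorphisms, agrees on $p$-elements with ordinary induction up to
a rational-valued factor. The third is a formula for certain characters of
special linear and unitary groups which have high level but need not be Lusztig
induced from any proper Levi subgroup.

The proof uses the classification of finite simple groups. It does not cover
$p=2$, and we make no claim for that prime.

Section~\ref{sec:pgroups} sets up the congruences.
Section~\ref{sec:reduction} reduces their proof to groups of Lie type, which
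are handled in Sections~\ref{sec:lie} and~\ref{sec:typeA}.
Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C} are deduced in
Section~\ref{sec:last}.

\section{Levels and characters of $p$-groups}\label{sec:pgroups}

From now on $p$ is odd. We follow the notation of \cite{Isaacs}, and write
$\Lin(G)$ for the group of linear characters of $G$. For $e\ge1$, let
$\sigma_e$ be the Galois automorphism that fixes the roots of unity of
$p'$-order and raises those of $p$-power order to the power $1+p^e$. Put
$\sigma:=\sigma_1$. A character has level at most $e$ if and only if it is
fixed by $\sigma_e$. Note that $\sigma_e$ has $p$-power order on each
cyclotomic field.

\begin{lemma}\label{lem:ext}
Let $N\unlhd G$, and let $\theta\in\Irr(N)$ be $G$-invariant of level at most
$e$, where $e\ge1$. There is a finite central extension $\wt G$ of $G$,
containing $N$ as a normal subgroup, to which $\theta$ has an extension of
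level at most $e$.
\end{lemma}

\begin{proof}
By the theory of projective representations \cite[Chapter~11]{Isaacs}, there is
such a central extension $G_0$ to which $\theta$ has some extension $\alpha_0$.
By Gallagher's theorem, $\alpha_0^{\sigma_e}=\alpha_0\lambda$ with
$\lambda\in\Lin(G_0/N)$. Iterating $\sigma_e$ shows that $\lambda$ has
$p$-power order. Put
\[
\wt G:=\{(g,z)\in G_0\times\CC^\times: z^{p^e}=\lambda(g)^{-1}\},\qquad
\mu(g,z):=z.
\]
Then $\mu^{\sigma_e}=\mu\lambda^{-1}$, so $\alpha_0\mu$ is fixed by $\sigma_e$.
\end{proof}

Let $\cR(G)$ be the ring of class functions, defined only on the $p$-elements
of $G$, whose restriction to $P\in\Syl_p(G)$ is a $\ZZ_{(p)}$-linear
combination of $\Irr(P)$. Let $\cR_e(G)$ be the subring of functions with
values in $\QQ_{p^e}$. Restriction, induction and inflation are defined for
these functions, and we view characters as elements of $\cR(G)$. The values of
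$\gamma\in\cR_1(G)$ are congruent to $\gamma(1)$ modulo the prime above $p$.
Since $\cR_1(G)$ is integral over $\ZZ_{(p)}$, it follows that $\gamma$ is a
unit whenever $p\nmid\gamma(1)$.

Let $Q$ be a $p$-group and $D\le Q$ a subgroup of index $p^i$. Then
$x^{p^i}\in D$ for all $x\in Q$, so
\begin{equation}\label{eq:mho}
\mho_j(Q)\le\mho_{j-i}(D)\qquad(j\ge i).
\end{equation}
If $R\unlhd Q$, $\nu\in\Lin(R)$ is $Q$-invariant and $\xi\in\cR(D)$, then
Mackey's formula gives
\begin{equation}\label{eq:mackey}
[(\Ind_D^Q\xi)_R,\nu]=|Q:DR|\,[\xi_{D\cap R},\nu_{D\cap R}].
\end{equation}

\begin{lemma}\label{lem:cong}
Let $Q$ be a $p$-group, $R\unlhd Q$, and $\nu\in\Lin(R)$ a $Q$-invariant
character. Let $j,e\ge1$.
\begin{enumerate}[\rm(a)]
\item If $R\le\mho_j(Q)$ and $|Q:D|\ge p^j$, then $p^j$ divides
$[(\Ind_D^Q\xi)_R,\nu]$ for all $\xi\in\cR(D)$.
\item If $R\le\mho_{j+e-1}(Q)$, $\gamma\in\cR_e(Q)$ and $\xi\in\cR(Q)$, then
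\[
[(\gamma\xi)_R,\nu]\equiv\gamma(1)[\xi_R,\nu]\pmod{p^j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The group $D$ lies in a subgroup of index $p^j$, which contains $R$ by
\eqref{eq:mho}. Now apply \eqref{eq:mackey}.

(b) We may assume that $\gamma$ is the sum of the $\langle\sigma_e\rangle$-orbit
of some $\psi\in\Irr(Q)$. As $p$ is odd, $\psi=\Ind_T^Q\lambda$ for a linear
character $\lambda$ with $\QQ(\lambda)=\QQ(\psi)$ \cite{Ford}. The orbit sum of
$\lambda$ is induced from $D:=\Ker(\lambda^{p^e})$, so
$\gamma=\Ind_D^Q\lambda_D$. If $|Q:D|\ge p^j$, then both sides are divisible by
$p^j$, by (a). Otherwise \eqref{eq:mho} gives
$R\le\mho_e(D)\le\Ker(\lambda_D)$. Then $R\le\Ker(\gamma)$ and the two sides
are equal.
\end{proof}

We fix an integer $\ell\ge1$ for this section and the next.

\begin{definition}
Let $Q$ be a $p$-group and $k\in\ZZ$. We call $\xi\in\cR(Q)$ \emph{$k$-null} if
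$p^j$ divides $[\xi_R,\nu]$ whenever
\[
1\le j\le\min(k,\ell),\qquad R\unlhd Q,\qquad
\mho_\ell(Q)\le R\le\mho_j(Q),
\]
and $\nu\in\Lin(R/\mho_\ell(Q))$ is $Q$-invariant. For a finite group $G$, let
$\cD_k(G)$ be the $\ZZ_{(p)}$-module of those $\chi\in\cR(G)$ such that
$\chi_Q$ is $(k-v(|G:Q|))$-null for every $p$-subgroup $Q$ of $G$.
\end{definition}

Clearly $\cD_{k+1}(G)\subseteq\cD_k(G)$. Also, $\chi\in\cD_k(G)$ if and only if
$\chi_P\in\cD_k(P)$, where $P\in\Syl_p(G)$.

\begin{lemma}\label{lem:depth}
Let $G$ be a finite group.
\begin{enumerate}[\rm(a)]
\item Let $H\le G$ and $i:=v(|G:H|)$. Restriction maps $\cD_k(G)$ into
$\cD_{k-i}(H)$, and induction maps $\cD_k(H)$ into $\cD_{k+i}(G)$.
\item Let $\wt G\to G$ be an epimorphism. Then $\chi\in\cR(G)$ lies in
$\cD_k(G)$ if and only if its inflation lies in $\cD_k(\wt G)$.
\item If $\gamma\in\cR_1(G)$ and $p^i\mid\gamma(1)$, then
$\gamma\cD_k(G)\subseteq\cD_{k+i}(G)$.
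\item Let $\mu\in\Lin(G)$. If $\lev(\mu)\le\ell$, then $\mu\cD_k(G)=\cD_k(G)$.
If $\lev(\mu)>\ell$, then $\mu\in\cD_1(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The claim on restriction is immediate. For induction, by Mackey's formula
it suffices to show that if $D$ has index $p^u$ in a $p$-group $Q$ and
$\xi\in\cR(D)$ is $k$-null, then $\Ind_D^Q\xi$ is $(k+u)$-null. Let $j,R,\nu$
be as in the definition. If $j\le u$, use Lemma~\ref{lem:cong}(a). If $j>u$,
then $\mho_\ell(D)\le R\le\mho_{j-u}(D)$. So $p^{j-u}$ divides $[\xi_R,\nu]$,
and \eqref{eq:mackey} supplies the factor $p^u$.

(b) Let $f:\wt Q\to Q$ be an epimorphism of $p$-groups, so that
$f(\mho_j(\wt Q))=\mho_j(Q)$. A test triple $(j,\wt R,\wt\nu)$ for $\wt Q$
either descends to one for $Q$, or $\wt\nu$ is non-trivial on
$\wt R\cap\Ker(f)$. In the second case $\wt\nu$ does not occur in any inflated
function. Conversely, a test triple $(j,R,\nu)$ for $Q$ lifts, with
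$\wt R:=f^{-1}(R)\cap\mho_j(\wt Q)$. So inflation preserves and reflects
$k$-nullity. Finally, if $\wt Q\le\wt G$ has image $Q\le G$, then
$v(|\wt G:\wt Q|)\ge v(|G:Q|)$, with equality when $\wt Q$ is a Sylow subgroup
of the preimage of $Q$.

(c) Apply Lemma~\ref{lem:cong}(b) with $e=1$. If $j\le i$ we are done, and
otherwise $R\le\mho_{j-i}(Q)$.

(d) In the first case $\mu$ is trivial on $\mho_\ell(Q)$ for each $p$-subgroup
$Q$, so it permutes the characters $\nu$. In the second case only
$Q\in\Syl_p(G)$ has to be tested. There $\mu$ is non-trivial on
$\mho_\ell(Q)$, so $[\mu_R,\nu]=0$.
\end{proof}

\section{A congruence for irreducible characters}\label{sec:reduction}

This section proves the following strengthening of Theorem~\ref{thm:C}, up to a
result on groups of Lie type.

\begin{theorem}\label{thm:depth}
Let $\chi\in\Irr(G)$ and $b:=v(\chi(1))$. If $b<\ell<\lev(\chi)$, then
$\chi\in\cD_{b+1}(G)$.
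\end{theorem}

Take a counterexample with $\chi(1)$ minimal and, subject to this, with $|G|$
minimal.

\subsection{Reduction to a product of components}\label{sub:components}

By Lemma~\ref{lem:depth}(b) and (d), $\chi$ is faithful and non-linear. If
$\chi=\Ind_H^G\psi$ with $H<G$, then $\lev(\psi)\ge\lev(\chi)$. The theorem
holds for $\psi$, and hence for $\chi$ by Lemma~\ref{lem:depth}(a). So $\chi$
is primitive. In particular, every abelian normal subgroup of $G$ is central
and cyclic.

Let $N\unlhd G$ be non-central. Then $\chi_N$ is a multiple of a non-linear
$\theta\in\Irr(N)$. Suppose that $\lev(\theta)\le e$, where $1\le e\le\ell$. By
Lemma~\ref{lem:ext} and Gallagher's theorem, on a central extension $\wt G$ we
have
\begin{equation}\label{eq:factor}
\chi=\alpha\beta,\qquad\alpha_N=\theta,\qquad\lev(\alpha)\le e,\qquad
\beta\in\Irr(\wt G/N).
\end{equation}
Then $\lev(\beta)>\ell$ and $\beta(1)<\chi(1)$, so by minimality
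\begin{equation}\label{eq:beta}
\beta\in\cD_{b-v(\theta(1))+1}(\wt G).
\end{equation}
If $e=1$, then Lemma~\ref{lem:depth}(c) and (b) give $\chi\in\cD_{b+1}(G)$.
Hence $\theta$ is not almost $p$-rational.

It follows that every normal $p'$-subgroup of $G$ is central. If $O_p(G)$ were
non-central, then by P.~Hall's theorem \cite[III.13.10]{Huppert} it would have
a characteristic extraspecial subgroup of exponent $p$. The characters of that
subgroup are almost $p$-rational, a contradiction. So the Fitting subgroup is
central, and $G$ has a component $S_1$.

From now on $N$ is the product of the $t$ conjugates of $S_1$. If $S_1$ is a
quotient of a quasisimple group $\bG^F$, with $\bG$ a simple simply connected
algebraic group, put $S:=\bG^F$. Otherwise put $S:=S_1$. Then $G$ acts on
$H:=S^t$, and there is a $G$-equivariant epimorphism $\pi:H\to N$. We may
choose it so that $\theta\circ\pi=\theta_0\times\cdots\times\theta_0$ with
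$\theta_0\in\Irr(S)$. We know that $\lev(\theta_0)\ge2$.

\subsection{Small characters}

\begin{definition}\label{def:small}
Let $S$ be quasisimple, $\theta_0\in\Irr(S)$ and $b_0:=v(\theta_0(1))$. We call
$\theta_0$ \emph{small} if it has an extension $\alpha_0$ to a finite group
$X\unrhd S$ with the following properties, where $T\in\Syl_p(X)$.
\begin{enumerate}[\rm(1)]
\item The image of $X$ in $\Aut(S)$ contains a Sylow $p$-subgroup of
$\Aut(S)_{\theta_0}$.
\item $\lev(\alpha_0)\le b_0+1$.
\item $(\alpha_0)_T$ is a sum of terms $\Ind_D^T(\mu\gamma)$, where
$\mu\in\Lin(D)$ has level at most $b_0+1$, $\gamma\in\cR_1(D)$, and $p^{b_0}$
divides $|T\cap S:D\cap S|\,\gamma(1)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:notsmall}
In our counterexample, $\theta_0$ is not small.
\end{proposition}

\begin{proof}
Suppose that it is. Put $e:=b_0+1$, so that $e\le b+1\le\ell$. Take $\alpha$
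and $\beta$ as in \eqref{eq:factor}, and let $P\in\Syl_p(\wt G)$. By (1), after
composing $\pi$ with an automorphism, we may assume that $P$ acts on $H$
through the image of $T\wr\Sym(t)$. Let $Y$ be the group of pairs in
$NP\times(X\wr\Sym(t))$ whose two entries induce the same automorphism of $H$.
It maps onto $NP$ and contains $H$ diagonally as a normal subgroup.

Let $\alpha_0^\wr$ be the character of $X\wr\Sym(t)$ afforded by the $t$-th
tensor power of a module for $\alpha_0$. On $Y$, both $\alpha$ and
$\alpha_0^\wr$ extend $\theta\circ\pi$, and both are fixed by $\sigma_e$. By
Gallagher's theorem, $\alpha=\lambda\alpha_0^\wr$, where $\lambda\in\Lin(Y)$
has level at most $e$. Choose $\wh P\in\Syl_p(Y)$ mapping into $T\wr\Sym(t)$,
and put $P_0:=\wh P\cap H=(T\cap S)^t$. It suffices to show that
$\lambda\alpha_0^\wr\beta\in\cD_{b+1}(\wh P)$.

We may replace each $\gamma$ in (3) by an actual character in $\cR_1(D)$ that
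is congruent to it modulo a large power of $p$. Indeed, the values of
$\alpha_0^\wr$ are products of values of $\alpha_0$, so this changes
$\alpha_0^\wr$ only by an element of $p^{b+1}\cR(\wh P)$. Then (3) describes a
$T$-module $\bigoplus_{\omega\in\Delta}V_\omega$ whose summands are permuted by
$T$. Its $t$-th tensor power is a sum of spaces indexed by $\Delta^t$, and
these are permuted by $\wh P$.

The stabilizer $D$ of a tuple acts on the corresponding space with a character
$\mu\gamma$. Here $\mu$ is linear, and its values are products of values of the
given linear characters. The values of $\gamma$ are products of values of the
given almost $p$-rational characters. The length of the $P_0$-orbit of the
tuple and the dimension of the space are both products over the coordinates.
Thus on $\wh P$ we have
\[
\alpha_0^\wr=\sum\Ind_D^{\wh P}(\mu\gamma),\qquad\lev(\mu)\le e,\quad
\gamma\in\cR_1(D),\quad p^{tb_0}\mid|P_0:D\cap P_0|\,\gamma(1).
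\]

Fix one term. The character $\beta$ has $P_0$ in its kernel, and $D$ maps onto
$DP_0/P_0$. By \eqref{eq:beta} and Lemma~\ref{lem:depth}(a),(b), we obtain
$\beta_D\in\cD_k(D)$ for $k=b-tb_0+1-v(|\wh P:DP_0|)$. Now
Lemma~\ref{lem:depth}(d), (c) and (a) place
$\Ind_D^{\wh P}(\lambda\mu\gamma\beta)$ in $\cD_{k'}(\wh P)$, where
\[
k'=b-tb_0+1+v(|P_0:D\cap P_0|)+v(\gamma(1))\ge b+1.
\]
So $\chi\in\cD_{b+1}(G)$, a contradiction.
\end{proof}

\subsection{Reduction to groups of Lie type in non-defining characteristic}

Since $p$ is odd, all irreducible characters of the alternating groups and
their double covers are almost $p$-rational. The same holds for the groups
$\bG^F$ in characteristic $p$; see \cite[Theorem~1.3]{TZ} and
\cite[Theorem~6.1]{NT21}. So these groups cannot occur as $S$. The next lemma
excludes finitely many more.

\begin{lemma}\label{lem:atlas}
Let $S$ be a covering group of a sporadic group or of ${}^2F_4(2)'$, or an
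exceptional covering group of an alternating group or of a simple group of Lie
type. Then every faithful $\theta_0\in\Irr(S)$ with $\lev(\theta_0)\ge2$ is
small.
\end{lemma}

\begin{proof}
The order of the outer automorphism group of $S/Z(S)$ has an odd prime divisor
only for $\PSL_3(4)$, $\PSU_6(2)$, ${}^2E_6(2)$, $\Omega_8^+(2)$ and
${}^2B_2(8)$. That prime is $3$, and an outer automorphism of order $3$ fixes
no non-trivial character of the exceptional part of the multiplier. So
Definition~\ref{def:small}(1) holds with $X=S$.

We use two facts from the character tables of these groups \cite{Atlas,GAP}.
First, $\lev(\theta_0)=2$ and $p\mid\theta_0(1)$; for the divisibility see also
the proof of \cite[Theorem~5.2]{HSF}. This gives (2). Second, the values of
$\theta_0$ on $p$-elements lie in $\QQ_p$, unless $p=3$, $S=J_3$ and
$\theta_0(1)=1920$. Outside this exception, (3) holds with the single term
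$\gamma=(\theta_0)_T$.

In the exceptional case, $b_0=1$ and $T$ has exponent $9$. The characters of
$J_3$ of $3'$-degree are almost $3$-rational, so $T/T'$ is elementary abelian
\cite{NT19}. Hence the sum of the linear constituents of $(\theta_0)_T$ lies in
$\cR_1(T)$, and its degree is divisible by $3$. Each other constituent is
induced from a linear character of a proper subgroup. This proves (3).
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:depth} (assuming
Theorem~\ref{thm:lie})}

By the classification, we are left with the situation of the following theorem.

\begin{theorem}\label{thm:lie}
Let $S=\bG^F$ be quasisimple, where $\bG$ is simple and simply connected in
characteristic $r\ne p$. Let $\pi:S^t\to G$ be a homomorphism with central
kernel and normal image. Suppose that $\chi\in\Irr(G)$ and that $\chi\circ\pi$
is a multiple of $\theta_0\times\cdots\times\theta_0$, where
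$\theta_0\in\Irr(S)$ is neither almost $p$-rational nor small. Then there are
an epimorphism $\wh G\to G$, a subgroup $J\le\wh G$, a character
$\eta\in\Irr(J)$ and a unit $\gamma\in\cR_1(J)$ such that
\begin{enumerate}[\rm(i)]
\item $\chi=\Ind_J^{\wh G}(\gamma\eta)$ on $p$-elements;
\item $\QQ(\chi)\subseteq\QQ(\eta)$, $\eta(1)\le\chi(1)$ and
$|J:\Ker(\eta)|<|G|$.
\end{enumerate}
\end{theorem}

Evaluating (i) at $1$ gives $b=v(|\wh G:J|)+v(\eta(1))$. By (ii) and
minimality, $\eta\in\cD_{v(\eta(1))+1}(J)$. Then (i) and Lemma~\ref{lem:depth}
give $\chi\in\cD_{b+1}(G)$. This contradiction proves Theorem~\ref{thm:depth}.

\section{Groups of Lie type}\label{sec:lie}

Here we prove Theorem~\ref{thm:lie}, apart from one family of characters that
is left to Section~\ref{sec:typeA}. Our general reference is \cite{GM}. We
write $\SL_n^\eps(q)$ and $\GL_n^\eps(q)$ for the linear groups when $\eps=1$
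and for the unitary groups when $\eps=-1$.

\subsection{Making automorphisms algebraic}\label{sub:algebraic}

Fix a regular embedding $\bG\le\wt\bG$ as follows. In type $A$ take
$\wt\bG=\GL_n$, with transpose-inverse as the graph automorphism. In the other
types take $\wt\bG=(\bG\times\bT_0)/Z(\bG)$, where $\bT_0$ is the standard
maximal torus. The adjoint group, the graph automorphisms and the standard
isogenies then act on $\wt\bG$. Put $\wt S:=\wt\bG^F$.

We use restriction of scalars, as in \cite{Digne,Ruhstorfer}. Write
$F=\rho F_0^m$, where $\rho$ is a possibly trivial graph automorphism. Here
$F_0$ is the exceptional isogeny if $\bG$ has one, and the standard Frobenius
map over $\FF_r$ otherwise. On $\wt\bG^m$ define
\[
\tau(g_1,\dots,g_m):=(g_2,\dots,g_m,\rho^{-1}(g_1)).
\]
Projection onto any factor identifies the fixed points of the Steinberg map
$F_0\tau^{-1}$ with $\wt S$. On these fixed points the algebraic automorphism
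$\tau$ acts as $F_0$. By the usual description of $\Aut(S)$, this group
therefore acts on $\wt\bG^m$ by algebraic automorphisms that commute with
$F_0\tau^{-1}$.

Taking $t$ copies, we obtain groups $\bH=\bG^{mt}\le\wt\bH=\wt\bG^{mt}$ and a
Steinberg map, again called $F$, with $H:=\bH^F=S^t$ and
$\wt H:=\wt\bH^F=\wt S^t$. The group $\Aut(H)$ acts on $\wt\bH$ by algebraic
automorphisms commuting with $F$, and inner automorphisms act by conjugation.

\subsection{Lusztig induction on $p$-elements}

Let $\bK$ be an $F$-stable connected reductive subgroup of $\wt\bH$, and let
$\eps_\bK$ be $-1$ raised to its $F$-rank. Let a finite group $\Gamma$ act on
$\bK$ by algebraic automorphisms commuting with $F$. For a $p$-element
$x\in\Gamma$ put
\[
\st_\bK(x):=\eps_\bC|\bC^F|_r,\qquad\text{where }\bC:=C_\bK(x)^\circ.
\]
The next proof is the argument of Curtis, Lehrer and Tits \cite{CLT}.

\begin{lemma}\label{lem:st}
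The function $\st_\bK$ is a unit of $\cR_1(\Gamma)$.
\end{lemma}

\begin{proof}
Consider the vector building of $\bK$. Its points are the real cocharacters,
each taken up to conjugation by the unipotent radical of the parabolic subgroup
that it defines. Let $\cB(\bK)$ be the set of points that $F$ multiplies by a
positive scalar. This is a finite union of open cones, one for each $F$-stable
parabolic subgroup. By the formula for the degree of the Steinberg character,
its compactly supported Euler characteristic is $\eps_\bK|\bK^F|_r$.

Since $x$ has order prime to $r$, a point fixed by $x$ has a representative
fixed by $x$. That representative is unique up to the centralizer of $x$ in the
unipotent radical. So $\cB(\bK)^x=\cB(\bC)$, and $\st_\bK(x)$ is the Lefschetz
number of $x$ on $\cB(\bK)$. Thus $\st_\bK\in\cR_1(\Gamma)$, and
$p\nmid\st_\bK(1)$.
\end{proof}

Suppose now that $K:=\bK^F$ is normal in $\Gamma$, that the action of $\Gamma$
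on $\bK$ extends its conjugation action on $K$, and that $K$ acts on $\bK$ by
conjugation. Then $\Gamma$ is the group of $F$-fixed points of a possibly
disconnected group $\bK\Gamma$. Let $\bL$ be an $F$-stable Levi complement in a
parabolic subgroup $\bQ=\bU\bL$ of $\bK$, and put $L:=\bL^F$. Let $J\le\Gamma$
normalize $\bL$ and $\bQ$, with $KJ=\Gamma$ and $K\cap J=L$. The groups
$\Gamma$ and $J$ act on the left and right of
\[
\wh\cY:=\{g\bU\in\bK\Gamma/\bU:g^{-1}F(g)\in\bU F(\bU)\}.
\]
The part of $\wh\cY$ in $\bK/\bU$ is the usual Deligne--Lusztig variety $\cY$.
For a $J$-module $W$ with character $\eta$, we have
$H^i_c(\wh\cY)\otimes_JW=H^i_c(\cY)\otimes_LW$. Let $R(\eta)$ be the
alternating sum of the characters of these $\Gamma$-modules. Part (a) below is
a case of the character formula of Digne and Michel \cite{DM94}; we include the
proof in our setting.

\begin{lemma}\label{lem:R}
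In this situation the following hold.
\begin{enumerate}[\rm(a)]
\item $\QQ(R(\eta))\subseteq\QQ(\eta)$. On $p$-elements,
$R(\eta)=\Ind_J^\Gamma(\gamma\eta)$, where $\gamma:=\st_\bL/\st_\bK$.
\item Let $\psi\in\Irr(L)$ be $J$-invariant. Suppose that
$H^i_c(\cY)\otimes_L\psi$ is non-zero for only one $i$, and that it then
affords $\theta\in\Irr(K)$. Then $(-1)^iR$ is a bijection
$\Irr(J|\psi)\to\Irr(\Gamma|\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Lambda(x,y)\in\ZZ$ be the Lefschetz number of
$g\bU\mapsto xgy^{-1}\bU$ on $\wh\cY$. Then
\[
R(\eta)(x)=|J|^{-1}\sum_{y\in J}\Lambda(x,y)\eta(y),
\]
which gives the first claim. Let $x$ be a $p$-element, and write $y=su$ with
$s$ the $r'$-part and $u$ the $r$-part of $y$. By \cite[Theorem~3.2]{DL},
$\Lambda(x,y)$ is the Lefschetz number of $u$ on the fixed points of $(x,s)$.

If $g\bU$ is such a fixed point, then $g^{-1}xg\in s\bU$. The semisimple
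elements of $s\bU$ are $\bU$-conjugate, so we may take $g^{-1}xg=s$. Then
$g^{-1}F(g)$ centralizes $s$ and lies in $\bU F(\bU)$. Hence it lies in
$C_\bU(s)C_{F(\bU)}(s)\subseteq\bC:=C_\bK(s)^\circ$. By Lang's theorem,
$g\in g_0\bC$ for some $g_0\in\Gamma$. So the fixed set is a disjoint union of
copies of the Deligne--Lusztig variety $\cY_s$ of $\bC$ and its Levi subgroup
$\bC\cap\bL=C_\bL(s)^\circ$. The copies are indexed by the cosets $g_0\bC^F$
with $g_0^{-1}xg_0=s$.

The element $u$ stabilizes a copy only if $u\in(\bC\cap\bL)^F$. By the degree
formula for Lusztig induction \cite[\S3.3]{GM}, the Lefschetz character of
$(\bC\cap\bL)^F$ on $\cY_s$ is a multiple of the regular character, of degree
$\gamma(s)|\bC^F|$. Thus $\Lambda(x,y)=0$ unless $u=1$, and
\[
\Lambda(x,s)=\gamma(s)\,|\{g_0\in\Gamma:g_0^{-1}xg_0=s\}|.
\]
This proves the formula.

(b) For $J$-modules lying over $\psi$, the functor $H^i_c(\cY)\otimes_L-$
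identifies $L$-homomorphisms with $K$-homomorphisms, compatibly with
$J/L\cong\Gamma/K$. So it is fully faithful. It takes $\Ind_L^J\psi$ to
$\Ind_K^\Gamma\theta$, and the claim follows.
\end{proof}

To check the hypothesis of (b) we use \cite[Th\'eor\`eme~B$'$]{BR}, applied at
a prime not dividing $|\wt H|$. Let $\wt\bL$ be an $F$-stable Levi subgroup of
$\wt\bH$ whose dual contains the centralizer of the semisimple element $\wt s$.
Then
\begin{equation}\label{eq:BR}
\begin{minipage}{0.85\textwidth}
on the Lusztig series $\cE(\wt L,\wt s)$ the cohomology is concentrated in one
degree, and it induces a bijection $\cE(\wt L,\wt s)\to\cE(\wt H,\wt s)$.
\end{minipage}
\end{equation}
Restriction to $H$ shows that the same concentration holds for every
irreducible constituent of a character in $\cE(\wt L,\wt s)$ on $\wt L\cap H$.

\subsection{Almost $p$-rational characters of $S$}\label{sub:rational}

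We need a consequence of Lusztig's multiplicity formulae; see
\cite[\S6]{DM90} and \cite[\S4.5]{GM}. Let $\wt s$ be a non-central semisimple
element in the dual of $\wt S$. Then at most two characters in
$\cE(\wt S,\wt s)$ have given multiplicities in all Deligne--Lusztig
characters, and at most one does if $\bG$ has type $A$ or $E_6$. Indeed, by
Jordan decomposition this is a statement about unipotent characters of the
centralizer of $\wt s$. The simple factors of the centralizer have classical
root systems, except for at most one of type $E_6$ or $E_7$. Unipotent
characters of classical type are separated by their multiplicities, except in
${}^2B_2$, which occurs at most once. In types $E_6$, $E_7$ and ${}^2B_2$ they
are separated up to pairs.

In types $A$ and $E_6$, let $\iota$ be the automorphism of $\wt\bG$ that
induces the graph automorphism on $\bG$ and inverts the centre. It commutes
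with $F$ and inverts $\wt S/S$. On the character lattice it acts as $-w$ for an
element $w$ of the Weyl group. So it takes each pair $(\wt\bT,\vartheta)$ to a
conjugate of $(\wt\bT,\vartheta^{-1})$. For a class function $f$ put
\[
f^*:=\overline{f\circ\iota}.
\]
Then $*$ fixes every Deligne--Lusztig character of $\wt S$. Hence it fixes
every irreducible character in type $A$, and every one with $\wt s$ non-central
in type $E_6$.

\begin{lemma}\label{lem:rational}
Let $\theta\in\Irr(S)$ lie under $\wt\theta\in\cE(\wt S,\wt s)$. Let $s$ be the
image of $\wt s$ in the dual group of $\bG$. Then $\theta$ is almost
$p$-rational in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $\wt\theta^\sigma=\wt\theta\lambda$ for some $\lambda\in\Lin(\wt S/S)$;
\item the order of $s$ is not divisible by $p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\wt s$ is central, then $\theta$ is unipotent. Unipotent characters are
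almost $p$-rational for odd $p$ \cite[\S4.5]{GM}. So assume that $\wt s$ is not
central.

(a) The automorphism $\sigma$ permutes the constituents of $\wt\theta_S$ and
commutes with the regular action of $\wt S/\wt S_\theta$ on them. So it acts as
a $p$-element $\delta$ of this group, which is a quotient of the group of
diagonal automorphisms. If $\delta\ne1$, then $\bG$ has type $A$ or $E_6$. In
that case $*$ also permutes the constituents. It commutes with $\sigma$ and
inverts $\delta$. As $p$ is odd, $\delta=1$.

(b) The $p$-th power of the $p$-part of $\wt s$ is central. It corresponds to a
character $\lambda\in\Lin(\wt S/S)$ of $p$-power order, and
$\vartheta^\sigma=\vartheta\lambda$ for all pairs $(\wt\bT,\vartheta)$ in the
series. So $\varphi\mapsto\varphi^\sigma\lambda^{-1}$ is a permutation of
$\cE(\wt S,\wt s)$ of $p$-power order that preserves all Deligne--Lusztig
multiplicities. Its orbits have length at most two, so it is trivial. Now
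apply~(a).
\end{proof}

\subsection{Choosing a Levi subgroup}

We begin the proof of Theorem~\ref{thm:lie}. Put
$\theta:=\theta_0\times\cdots\times\theta_0\in\Irr(H)$. The group $G$ acts on
$\wt\bH$ through $\Aut(H)$ and fixes $\theta$. Let
$\wh G:=H\rtimes G\le\wt H\rtimes G$. The map $(h,g)\mapsto\pi(h)g$ is an
epimorphism $\wh G\to G$ whose kernel $K_0$ acts trivially on $\wt\bH$. We
inflate $\chi$ to $\wh G$.

Choose $\wt\theta\in\cE(\wt H,\wt s)$ over $\theta$. Among the pairs
$(\wt\bT,\vartheta)$ belonging to this series, consider those for which $F$
stabilizes a positive system in the root system of $\vartheta$. These
\emph{maximally split} pairs form one $\wt H$-class \cite[\S5]{DL}. Fix one of
them, let $W_\vartheta$ be the Weyl group of its root system, and put
$\bT:=\wt\bT\cap\bH$. Let $E$ be the group of all $g\in\wt H\rtimes G$ that
normalize $\wt\bT$ and satisfy
\begin{equation}\label{eq:E}
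\vartheta^g=\vartheta\lambda\quad\text{and}\quad
\wt\theta^g=\wt\theta\lambda\qquad\text{for some }\lambda\in\Lin(\wt H/H).
\end{equation}

For every $g\in\wt H\rtimes G$ there is such a $\lambda$ with
$\wt\theta^g=\wt\theta\lambda$. For any choice of it, the pairs
$(\wt\bT,\vartheta)^g$ and $(\wt\bT,\vartheta\lambda)$ are maximally split in
the same series, hence $\wt H$-conjugate. As $\wt H=H\wt\bT^F$ and
$\wt\bT^F\le E$, it follows that $\wh G=H(E\cap\wh G)$. It also follows that
each $\lambda$ fixing $\wt\theta$ arises in \eqref{eq:E} from some
$g\in E\cap\wt H$.

The group $E$ normalizes $W_\vartheta$. Let $B$ be the group of automorphisms
of $\bT$ that they generate, and let $\bS:=C_\bT(B)^\circ$. Since $F$
normalizes $B$, the torus $\bS$ is $F$-stable.

\begin{proposition}\label{prop:induced}
If $\bS\ne1$, then the conclusion of Theorem~\ref{thm:lie} holds.
\end{proposition}

\begin{proof}
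The group $\wt\bL:=C_{\wt\bH}(\bS)$ is a proper $F$-stable Levi subgroup. A
generic cocharacter of $\bS$ defines a parabolic subgroup with Levi complement
$\wt\bL$, and $E$ normalizes both. The Weyl group of $\wt\bL$ contains
$W_\vartheta$, so \eqref{eq:BR} applies. Thus $\wt\theta$ corresponds to a
unique $\wt\psi\in\Irr(\wt L)$ in the series of $(\wt\bT,\vartheta)$. By this
uniqueness, $\wt\psi^g=\wt\psi\lambda$ for $g$ and $\lambda$ as in
\eqref{eq:E}.

Put $\bL:=\wt\bL\cap\bH$ and $L:=\bL^F$. Since $E\cap\wt H\le\wt L$, every
$\lambda$ that fixes $\wt\theta$ also fixes $\wt\psi$. The converse is clear.
As $\wt H/H\cong\wt L/L$ is abelian, we obtain
\[
[\wt\psi_L,\wt\psi_L]=[\wt\theta_H,\wt\theta_H].
\]
Up to a fixed sign, $R_\bL^\bH$ takes $\wt\psi_L$ to $\wt\theta_H$, and it
takes each constituent of $\wt\psi_L$ to a non-zero character. The equality of
norms forces it to be a bijection between the two sets of irreducible
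constituents. Let $\psi$ correspond to $\theta$.

The group $J:=L(E\cap\wh G)$ permutes the constituents of $\wt\psi_L$
compatibly with this bijection, so it fixes $\psi$. Also $HJ=\wh G$ and
$H\cap J=L$. By Lemma~\ref{lem:R}(b), $\chi=\pm R(\eta)$ for some
$\eta\in\Irr(J|\psi)$. Lemmas~\ref{lem:st} and~\ref{lem:R}(a) give (i) and
$\QQ(\chi)\subseteq\QQ(\eta)$. Moreover $\chi(1)=|H:L|_{r'}\,\eta(1)$.

Finally, $K_0\le J$ acts on $H^i_c(\cY)\otimes_LW$ only through $W$. Hence
$K_0\le\Ker(\eta)$, and $|J:K_0|<|G|$ because $L<H$.
\end{proof}

\subsection{The case $\bS=1$}

Choose one factor $\wt\bG$ of $\wt\bH$. Projecting onto it, we now write
$\wt\theta$, $\wt s$, $\bT$ and $\vartheta$ for the corresponding objects of
$\wt S$. The constituents of $\wt\theta_S$ are $\Aut(S)$-conjugate to
$\theta_0$. Let $B_1$ be the stabilizer of this factor in $B$. It has no
non-zero fixed vector in $X(\bT)\otimes\RR$, since summing such a vector over
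the $B$-orbit of the factor would give $\bS\ne1$.

Suppose first that $\bG$ is not of type $A$. We argue with the alcove, as in
the classification of quasi-isolated elements \cite{Bonnafe}. Here $X(\bT)$ is
the weight lattice of the root system $\Phi$. The element $s$ corresponds to a
point of $X(\bT)\otimes\QQ/\ZZ$ fixed by $B_1\le\Aut(\Phi)$. Lift it to a point
$x\in X(\bT)\otimes\RR$. Then $x$ is the only fixed point of its stabilizer in
$X(\bT)\rtimes\Aut(\Phi)$.

We may assume that $x$ lies in the closed fundamental alcove. Its vertices are
$\varpi_i/n_i$, where $\varpi_0=0$, $n_0=1$, and the other $n_i$ are the
coefficients of the highest coroot. The stabilizer of $x$ is generated by the
reflections in the walls through $x$ and the symmetries of the alcove that fix
$x$. So it fixes the barycentre of each orbit of these symmetries on the
vertices of the facet containing $x$. Hence $x$ is the barycentre of a single
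orbit, of length $k$ say, on which $n_i$ is constant. The order of $s$ then
divides $kn_i$. Outside type $A$ we have $k\le4$ and $n_i\le6$, and $k=3$
forces $n_i\le2$. So $p^2\nmid kn_i$. By Lemma~\ref{lem:rational}(b),
$\theta_0$ is almost $p$-rational, contrary to hypothesis.

Thus $S=\SL_n^\eps(q)$. The character $\wt\theta$ is labelled by a function
$\Pi$ from $\overline\FF_r^\times$ to partitions. It is supported on the
eigenvalues of $\wt s$ and invariant under $\xi\mapsto\xi^{\eps q}$. We
identify $\Lin(\wt S/S)$ with the roots of unity of order dividing $q-\eps$,
which act on labels by translation. The automorphism $\sigma$ moves labels by
$\xi\mapsto\xi\xi_p^p$, where $\xi_p$ is the $p$-part of $\xi$. Let $\Omega$ be
the stabilizer of $\wt\theta$ in $\Lin(\wt S/S)$. Its order divides both $n$
and $q-\eps$.

Each element of $B_1$ acts on the $n$ coordinates as a permutation or as minus
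a permutation. Those of the first kind come from $W_\vartheta$ and from
elements of $E$ that fix $\wt\theta$. By \eqref{eq:E} they preserve each
$\Omega$-coset of eigenvalues. Those of the second kind act on these cosets by
an involution $\xi\Omega\mapsto c\xi^{-1}\Omega$. If this involution
interchanged two cosets, the difference of their indicator vectors would be
fixed by $B_1$. If there are no elements of the second kind, then all indicator
vectors are fixed, so there is only one coset. In every case
\begin{equation}\label{eq:ratio}
(\xi/\xi')^2\in\Omega\qquad\text{for all eigenvalues }\xi,\xi'\text{ of }\wt s.
\end{equation}

Fix an eigenvalue $\xi$ and put $c:=\xi_p^p$. By \eqref{eq:ratio} and the
$\Omega$-invariance of $\Pi$, the label of $\wt\theta^\sigma$ is the translate
of $\Pi$ by $c$. If $c^{\eps q-1}=1$, then Lemma~\ref{lem:rational}(a) makes
$\theta_0$ almost $p$-rational. So $\xi_p^{\eps q-1}$ has order at least $p^2$,
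and it lies in $\Omega$ by \eqref{eq:ratio}. Therefore $p^2$ divides $n$ and
$q-\eps$, and the orbit of $\xi$ under the $\eps q$-th power map has length
divisible by $p$. The next theorem shows that $\theta_0$ is small, and so
completes the proof of Theorem~\ref{thm:lie}.

\begin{theorem}\label{thm:typeA}
Let $S=\SL_n^\eps(q)$, where $p^2$ divides $n$ and $q-\eps$. Let
$\theta\in\Irr(S)$ lie under $\wt\theta\in\cE(\wt S,\wt s)$. Suppose that all
orbits of $\xi\mapsto\xi^{\eps q}$ on the eigenvalues of $\wt s$ have length
divisible by $p$. Then $\theta$ is small.
\end{theorem}

\section{Linear and unitary groups}\label{sec:typeA}

We prove Theorem~\ref{thm:typeA} by writing an extension of $\theta$, on
$p$-elements, as a function induced from a subgroup normalizing a Levi
subgroup. This subgroup need not normalize a parabolic subgroup, so
Lemma~\ref{lem:R} applies only after we induce to $\wt S$. The resulting
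ambiguities are removed by the operation $*$ of \S\ref{sub:rational}. We
repeatedly use the following remark: a permutation that inverts a regular
action of an abelian group of odd order has exactly one fixed point.

\subsection{Setup}

We keep the notation of \S\ref{sub:algebraic}, with $t=1$. Let $A$ be the Sylow
$p$-subgroup of $\langle\tau\rangle$. It commutes with $\iota$ and permutes the
factors of $\wt\bH$ freely. The group $\wt SA:=\wt S\rtimes A$ induces a normal
subgroup of $p'$-index in $\Aut(S)$.

\begin{lemma}\label{lem:cover}
If $x\in\wt SA$ is a $p$-element, then $C_{\wt S}(x)$ maps onto
$C_{\wt S/S}(x)$.
\end{lemma}

\begin{proof}
The group $C_{\wt\bH}(x)$ is a product of centralizers of semisimple elements
of $\GL_n$, one for each orbit of $x$ on the factors. The determinant maps it
onto $C_{\wt\bH/\bH}(x)$. The kernel is a product of centralizers of semisimple
elements in $\SL_n$, so it is connected. Now apply Lang's theorem.
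\end{proof}

Let $S^+/S$ be the Hall $p'$-subgroup of the cyclic group $\wt S/S$, and put
$C:=\wt S/S^+$. The set $\Irr(S^+|\theta)$ has $p'$-size. Choose $\theta^+$ in
it that is invariant under a Sylow $p$-subgroup of $(\wt SA)_\theta$. After
twisting $\wt\theta$ by a linear character, we may assume that it lies over
$\theta^+$. Put $S_1:=\wt S_{\theta^+}$ and $\Omega:=\Lin(\wt S/S_1)$. Then
$\Omega$ is the stabilizer of $\wt\theta$ in $\Lin(C)$.

The group $\wt S/S_1$ acts regularly on the constituents of $\wt\theta_{S^+}$,
and $*$ inverts this action. Replacing $\theta$ and $\theta^+$ by conjugates,
we may assume that $\theta^+$ is the unique constituent fixed by $*$. Replace
$A$ by the stabilizer in $A$ of the set of constituents, and write
$A=\langle\varphi\rangle$. Since $A$ commutes with $*$, it fixes $\theta^+$. So
the inertia group of $\theta^+$ is $Y:=S_1\rtimes A$.

Let $\theta_1\in\Irr(S_1)$ be the Clifford correspondent of $\wt\theta$. It
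extends $\theta^+$ and is fixed by $*$. Write
$\theta_1\circ\varphi=\theta_1\lambda$ with $\lambda\in\Lin(S_1/S^+)$. Put
$Z:=\lambda(S_1)\le\CC^\times$, with tautological character $\omega$. We let
$A$ act on $S_1\times Z$ by
\[
\varphi(h,z):=(\varphi(h),z\lambda(h)^{-1}).
\]
This is an action of $A$, because $\varphi^{|A|}$ fixes $\theta_1$. It commutes
with $\iota$ if we let $\iota$ invert $Z$. The group
$\wh Y:=(S_1\times Z)\rtimes A$ is a central extension of $Y$, and
$\theta_1\times\omega$ is invariant in it. The operation $*$ inverts the
regular action of $\Lin(A)$ on the extensions of $\theta_1\times\omega$ to
$\wh Y$. Let $\alpha$ be the unique extension fixed by $*$.

\subsection{An induced function}

Let $\bL\le\wt\bH$ be the Levi subgroup dual to the centralizer of $\wt s$, and
put $L:=\bL^F$. Then $\wt\theta=\eps_0R_\bL^{\wt\bH}(\wh s\upsilon)$, where
$\eps_0$ is a sign, $\wh s\in\Lin(L)$, and $\upsilon$ is a unipotent, hence
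rational-valued, character of $L$. The character $\wt\theta$ determines the
$\wt S$-class of the triple $(\bL,\wh s,\upsilon)$. This correspondence
respects automorphisms, complex conjugation and twisting by linear characters.
Put $L^+:=L\cap S^+$ and $L_1:=L\cap S_1$, and note that $L/L^+\cong C$.

Let $\wt M$ be the stabilizer of $(\bL,\wh s_{L^+},\upsilon)$ in $\wt SA$. Put
$M:=\wt M\cap Y$ and $M^+:=\wt M\cap S^+$, and let $\wh M$ be the preimage of
$M$ in $\wh Y$. By the correspondence, $S^+\wt M=\wt SA$, so $S^+M=Y$. Also,
$w\mapsto\wh s^w/\wh s$ induces an isomorphism $M^+/L^+\cong\Omega$.

Since $\wt\theta^*=\wt\theta$, some $\iota'\in S\iota$ normalizes $\bL$,
inverts $\wh s$ and fixes $\upsilon$. It normalizes $\wt M$ and $M$. On these
groups we define $*$ by means of $\iota'$. On groups containing $S$ this agrees
with the earlier definition, and $*$ commutes with induction.

As $\Omega$ is cyclic, $\wh s_{L^+}$ has $|\Omega|$ extensions to $M^+$.
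Conjugation by $l\in L$ multiplies each of them by
$w\mapsto(\wh s^w/\wh s)(l)^{\pm1}$. So $L/L_1$ permutes them regularly, and
exactly one of them, say $\mu_0$, is fixed by $*$. Choose
$y\in M\cap S^+\varphi$, so that $M=M^+L_1\langle y\rangle$. Since $y$ commutes
with $\iota'$ modulo $M^+$, it fixes $\mu_0$.

There is a unique linear character of $M^+L_1\times Z$ that restricts to
$\mu_0$, $\wh s_{L_1}$ and $\omega$. The relation
$\theta_1\circ\varphi=\theta_1\lambda$ and the correspondence give
$\wh s_{L_1}\circ y=\wh s_{L_1}\lambda$. So this linear character is invariant
in $\wh M$. It is also fixed by $*$. Let $\mu\in\Lin(\wh M)$ be its unique
extension fixed by $*$.

Since $\wt M/L$ has odd order, $\upsilon$ has a unique real-valued extension
$\wh\upsilon$ to $\wt M$ \cite[\S2]{NT08}. By uniqueness, $\wh\upsilon$ is
rational-valued and fixed by $*$. The same is true of the unit
$\gamma:=\st_\bL/\st_{\wt\bH}\in\cR_1(\wt M)$. Define
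\[
\alpha':=\eps_0\Ind_{\wh M}^{\wh Y}(\mu\wh\upsilon\gamma)\in\cR(\wh Y).
\]

\begin{proposition}\label{prop:formula}
We have $\alpha=\alpha'$ on the $p$-elements of $\wh Y$.
\end{proposition}

\begin{proof}
Let $x\in\wh Y$ be a $p$-element, and let $A'\le A$ be generated by its image.
Write $Y'$, $\wh Y'$, $M'$ and $\wt M'$ for the preimages of $A'$ in $Y$,
$\wh Y$, $M$ and $\wt M$. We also write $x$ for its image in $Y'$. Let $\cL$ be
the set of those $\nu\in\Lin(\wh Y'/S^+)$ that are trivial on $A'$ and equal to
$\omega^{-1}$ on $Z$.

Suppose that $\cL$ is empty. Then $Z$ meets the derived subgroup of
$\wh Y'/S^+$ non-trivially. Each element of this derived subgroup is a
commutator $[h,x]$ with $h\in S_1/S^+$. By Lemma~\ref{lem:cover}, there is
$h\in S_1$ that centralizes $x$ in $Y$ but satisfies $x^h=xz$ in $\wh Y$, with
$1\ne z\in Z$. Both $\alpha$ and $\alpha'$ transform by $\omega$ under $Z$, so
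both vanish at $x$.

Now let $\nu\in\cL$. It is fixed by $*$. The functions $\alpha\nu$ and
$\alpha'\nu$ descend to $Y'$, and $\mu\nu$ descends to $M'$. Choose
$\wt\nu\in\Lin(C)$ extending $\nu_{S_1}$. Then
$\xi:=\Ind_{Y'}^{\wt SA'}(\alpha\nu)$ extends $\wt\theta\wt\nu$.

Since $\wt M'=LM'$, the restriction of $\Ind_{M'}^{\wt M'}(\mu\nu)$ to $L$ is
$\sum_{\kappa\in\Omega}\wh s\wt\nu\kappa$. This is a single orbit under $M^+$.
So $\Ind_{M'}^{\wt M'}(\mu\nu)$ is induced from a linear character $\wh\mu$ of
the stabilizer $J$ of $\wh s\wt\nu$ in $\wt M'$. We have $J\cap\wt S=L$ and
$\wt SJ=\wt SA'$. As $J/L\cong A'$ permutes the factors of $\wt\bH$ freely, $J$
normalizes a parabolic subgroup with Levi complement $\bL$. By \eqref{eq:BR}
and Lemma~\ref{lem:R}, the character $\xi':=\eps_0R(\wh\mu\wh\upsilon_J)$ also
extends $\wt\theta\wt\nu$. On $p$-elements,
\[
\xi'=\eps_0\Ind_J^{\wt SA'}(\wh\mu\wh\upsilon\gamma)
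=\eps_0\Ind_{M'}^{\wt SA'}(\mu\nu\wh\upsilon\gamma)
=\Ind_{Y'}^{\wt SA'}(\alpha'\nu).
\]

By Gallagher's theorem, $\xi'=c\xi$ on the coset $\wt Sx$, where $c$ is a root
of unity of $p$-power order. This coset is $\iota$-stable, and both $\xi$ and
$\xi'$ are fixed by $*$ on $p$-elements. Hence $c\xi(x)=\overline c\,\xi(x)$.
So either $c=1$ or $\xi(x)=0$, and in both cases $\xi'(x)=\xi(x)$. We have
shown that
\begin{equation}\label{eq:twists}
\Ind_{Y'}^{\wt SA'}\bigl((\alpha-\alpha')\nu\bigr)(x)=0
\qquad\text{for all }\nu\in\cL.
\end{equation}

Fix $\nu_0\in\cL$ and put $f:=(\alpha-\alpha')\nu_0$. As $\nu$ varies,
$\nu/\nu_0$ runs over the linear characters of $Y'/S^+[S_1,A']A'$. Multiply
\eqref{eq:twists} by $\overline{(\nu/\nu_0)(x)}$ and average over $\nu$. We get
$\sum_\delta f(x^\delta)=0$, where $\delta$ runs over representatives of those
cosets in $\wt S/S_1$ for which $x^\delta\in xS^+[S_1,A']$. After changing such
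a $\delta$ by an element of $S_1$, we may assume that it centralizes $x$ modulo
$S^+$. By Lemma~\ref{lem:cover}, $x^\delta$ is then $S^+$-conjugate to $x$. So
the sum is a positive multiple of $f(x)$, and $f(x)=0$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:typeA}}

Let $X:=\wh Y_\theta$ and $T\in\Syl_p(X)$. By the choice of $\theta^+$,
Definition~\ref{def:small}(1) holds. We have $S^+X=\wh Y$, and $\theta^+_S$ is
multiplicity-free. So $\alpha=\Ind_X^{\wh Y}\alpha_0$ for an extension
$\alpha_0$ of $\theta$, and $|\wh Y:X|$ is prime to $p$.

Let $x\in T$. By coprime action on $S^+/S$ and Lemma~\ref{lem:cover}, each
coset of $X$ fixed by $x$ has a representative in $C_{S^+}(x)$. Thus
$\alpha=\varrho\alpha_0$ on $T$, where $\varrho$ is the permutation character
on $\wh Y/X$. This is a unit of $\cR_1(T)$. By Proposition~\ref{prop:formula}
and Mackey's formula,
\[
(\alpha_0)_T=\sum_g\Ind_{D_g}^T\bigl(\mu^g\cdot
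\eps_0\varrho^{-1}(\wh\upsilon\gamma)^g\bigr),\qquad D_g:=T\cap\wh M^g,
\]
where $g$ runs over double coset representatives. Evaluating the proposition at
$1$ gives
\[
b_0:=v(\theta(1))=v(|S^+:M^+|\,\upsilon(1)).
\]
Since $|D_g\cap S|\le|M^+|_p$, the divisibility in
Definition~\ref{def:small}(3) holds.

For the two conditions on levels, it suffices to show that $T$ has exponent at
most $p^{b_0+1}$. Put $d:=v(q-\eps)$. Then $|Z|\le p^d$. Since $q$ is an
$|A|$-th power, $|A|\le p^{d-1}$. The $p$-elements of $\wt S$ have order at
most $p^dn$. So
\[
v(\exp(T))\le3d-1+\log_pn.
\]

By the hypothesis on the eigenvalues, $|L|$ divides the order of
$\GL_{n/p}^\eps(q^p)$. Hence $\wt\theta(1)$ is divisible by the product of the
numbers $(\eps q)^i-1$ with $1\le i\le n$ and $p\nmid i$. Also
$\wt\theta(1)/\theta(1)$ divides $q-\eps$. Therefore
\[
b_0\ge d\,(n-n/p-1)\ge d\,(2n/3-1).
\]
As $n\ge9$, we conclude that
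\[
b_0+1-v(\exp(T))\ge d\,(2n/3-4)+2-\log_3n>0.
\]
This proves Theorem~\ref{thm:typeA}, and with it Theorems~\ref{thm:lie}
and~\ref{thm:depth}.

\section{Proofs of the main theorems and further remarks}\label{sec:last}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Theorem~\ref{thm:depth}, $\chi_P$ is $(b+1)$-null. Take $j=b+1$,
$R=\mho_\ell(P)$ and $\nu=1_R$ in the definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The values of $\chi_P$ lie in $\QQ_{|P|}\cap\QQ_{c(\chi)}=\QQ_{p^a}$. As $p$ is
odd, $\QQ_p(\chi_P)=\QQ_{p^e}$ for some $1\le e\le a$. We must show that
$a-e\le b:=v(\chi(1))$.

Suppose not, and put $\ell:=e+b$ and $R:=\mho_\ell(P)$. Then $b<\ell<a$, so
$p^{b+1}$ divides $[\chi_R,1_R]$ by Theorem~\ref{thm:C}. On the other hand,
Lemma~\ref{lem:cong}(b) with $\gamma=\chi_P$, $\xi=1_P$ and $j=b+1$ gives
\[
[\chi_R,1_R]\equiv\chi(1)\pmod{p^{b+1}}.
\]
This contradicts $v(\chi(1))=b$.
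\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
That (ii) implies (i) is \cite[Theorem~A]{HNT}. Assume (i). We may suppose that
$a\ge1$. The $p$-part of $[\FF\QQ_{p^a}:\FF]$ is
\[
[\QQ_{p^a}(\chi):\QQ_p(\chi)]=[\QQ_{p^a}:\QQ_{p^a}\cap\QQ_p(\chi)].
\]
This divides $[\QQ_{p^a}:\QQ_p(\chi_P)]$, and hence it divides $\chi(1)$ by
Theorem~\ref{thm:A}.
\end{proof}

The example in the Introduction shows that Theorem~\ref{thm:A} is sharp for all
$a>b$. The theorem also restricts groups whose $p$-elements are almost
rational. If every $p$-element of $G$ is conjugate to its $(1+p)$-th power,
then $c(\chi)_p$ divides $p\chi(1)$ for every $\chi\in\Irr(G)$.

The prime $2$ needs further ideas. Lemma~\ref{lem:ext} already fails there for
$e=1$: the character of degree $2$ of $Q_8\unlhd\GL_2(3)$ is rational, but it
has no $2$-rational extension to any central extension of $\GL_2(3)$. The
uniqueness arguments of Section~\ref{sec:typeA} also depend on $p$ being odd.
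We leave open the question of Isaacs and Navarro, and the conjecture of Hung,
Navarro and Tiep, for $p=2$.

\begin{thebibliography}{99}

\bibitem{Bonnafe} C.~Bonnaf\'e, Quasi-isolated elements in reductive groups,
\emph{Comm. Algebra} \textbf{33} (2005), 2315--2337.

\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier, Cat\'egories d\'eriv\'ees et
vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}
\textbf{97} (2003), 1--59.

\bibitem{GAP} T.~Breuer, \emph{The GAP Character Table Library}, GAP package
CTblLib.

\bibitem{Atlas} J.\,H. Conway, R.\,T. Curtis, S.\,P. Norton, R.\,A. Parker and
R.\,A. Wilson, \emph{Atlas of Finite Groups}, Oxford University Press, 1985.

\bibitem{CLT} C.\,W. Curtis, G.\,I. Lehrer and J.~Tits, Spherical buildings and
the character of the Steinberg representation, \emph{Invent. Math.} \textbf{58}
(1980), 201--210.

\bibitem{DL} P.~Deligne and G.~Lusztig, Representations of reductive groups
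over finite fields, \emph{Ann. of Math.} \textbf{103} (1976), 103--161.

\bibitem{Digne} F.~Digne, Descente de Shintani et restriction des scalaires,
\emph{J. London Math. Soc.} \textbf{59} (1999), 867--880.

\bibitem{DM90} F.~Digne and J.~Michel, On Lusztig's parametrization of
characters of finite groups of Lie type, \emph{Ast\'erisque} \textbf{181--182}
(1990), 113--156.

\bibitem{DM94} F.~Digne and J.~Michel, Groupes r\'eductifs non connexes,
\emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{27} (1994), 345--406.

\bibitem{Ford} C.\,E. Ford, Characters of $p$-groups, \emph{Proc. Amer. Math.
Soc.} \textbf{101} (1987), 595--601.

\bibitem{GM} M.~Geck and G.~Malle, \emph{The Character Theory of Finite Groups
of Lie Type: A Guided Tour}, Cambridge University Press, 2020.

\bibitem{Hung} N.\,N. Hung, On the $p$-rationality of Deligne--Lusztig
characters, arXiv:2608.17871.

\bibitem{HMM} N.\,N. Hung, G.~Malle and A.~Mar\'oti, On almost $p$-rational
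characters of $p'$-degree, \emph{Forum Math.} \textbf{34} (2022).

\bibitem{HNT} N.\,N. Hung, G.~Navarro and P.\,H. Tiep, Primes and the field of
values of characters, arXiv:2601.15987.

\bibitem{HSF} N.\,N. Hung and A.\,A. Schaeffer Fry, The $p$-rationality of
height-zero characters, arXiv:2412.05703.

\bibitem{Huppert} B.~Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem{Isaacs} I.\,M. Isaacs, \emph{Character Theory of Finite Groups},
Academic Press, 1976.

\bibitem{NT08} G.~Navarro and P.\,H. Tiep, Rational irreducible characters and
rational conjugacy classes in finite groups, \emph{Trans. Amer. Math. Soc.}
\textbf{360} (2008), 2443--2465.

\bibitem{NT19} G.~Navarro and P.\,H. Tiep, Sylow subgroups, exponents, and
character values, \emph{Trans. Amer. Math. Soc.} \textbf{372} (2019),
4263--4291.

\bibitem{NT21} G.~Navarro and P.\,H. Tiep, The fields of values of characters
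of degree not divisible by $p$, \emph{Forum Math. Pi} \textbf{9} (2021), e2.

\bibitem{Ruhstorfer} L.~Ruhstorfer, Jordan decomposition for the
Alperin--McKay conjecture, \emph{Adv. Math.} \textbf{394} (2022), 108031.

\bibitem{TZ} P.\,H. Tiep and A.\,E. Zalesski\u{\i}, Unipotent elements of
finite groups of Lie type and realization fields of their complex
representations, \emph{J. Algebra} \textbf{271} (2004), 327--390.

\bibitem{ZL} Y.~Zhou and H.~Liu, On character conductors and Sylow
$p$-subgroups, arXiv:2611.17993.

\end{thebibliography}

\end{document}
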